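\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Fourier coefficients of Siegel cusp forms]{Finite Heisenberg groups and the Fourier coefficients of Siegel cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

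\begin{document}

\begin{abstract}
We prove the bound $a(T)\ll(\det T)^{k/2-n/14+\epsilon}$ for all Fourier coefficients of a Siegel cusp form of degree $n\geq7$, weight $k$ and any level. We also bound the Petersson norms of its Fourier--Jacobi coefficients with matrix index. The proofs rest on a new inequality for sums of projections in a finite Heisenberg group and on a weighted count of the double cosets attached to a Jacobi Poincar\'e series.
\end{abstract}

\maketitle

\section{Introduction}

The conjecture of Resnikoff and Salda\~na is an analogue of the Ramanujan conjecture for the Fourier coefficients of Siegel cusp forms. In degree $n\geq2$ these coefficients are not Hecke eigenvalues, and much less is known about their size than in degree one. The conjecture predicts a saving over Hecke's bound that grows linearly in $n$, while the savings in the literature tend to zero. In this paper we obtain the saving $n/14$, which is asymptotically two sevenths of the conjectured one. No restriction is placed on the content, the discriminant or the shape of the index.

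\subsection{The main results}
Let $\Gamma=\Gamma(q)$ be a principal congruence subgroup of $\Sp_{2n}(\Z)$, and let
\[
F(Z)=\sum_{T>0}a_F(T)e(\tr TZ)
\]
be a Siegel cusp form of weight $k\in\mathbb{N}$ for $\Gamma$. We say that $\delta$ is a \emph{saving} if
\begin{equation}\label{saving}
a_F(T)\ll_{F,\epsilon}(\det T)^{k/2-\delta+\epsilon}.
\end{equation}
Hecke's argument gives $\delta=0$, and Resnikoff and Salda\~na \cite{RS} proposed $\delta=(n+1)/4$. By Rankin--Selberg theory no larger value is possible, and certain lifts have to be excluded from the conjecture, see \cite{BR,Ko2}.

For $n=2$ and $q=1$, Kitaoka \cite{Ki} obtained $\delta=1/4$ and Kohnen \cite{Ko1} obtained $\delta=13/36$. This was recently improved to $5/12$ in \cite{Deg2}. In general degree, B\"ocherer and Kohnen \cite{BK} proved for $q=1$ and $k>n+1$ that
\[
\delta=\frac1{2n}+\Big(1-\frac1n\Big)\Big(4(n-1)+4\Big\lfloor\frac{n-1}2\Big\rfloor+\frac2{n+2}\Big)^{-1}
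\]
is a saving. We refer to \cite{Bre,Bri} for refinements, and to \cite{IK} for the case of Ikeda lifts, where an explicit formula is available. Our main result is the following.

\begin{theorem}\label{th_main}
Let $n\geq7$. For all $T$ and all $\epsilon>0$ we have
\[
a_F(T)\ll_{F,\epsilon}(\det T)^{\frac k2-\frac n{14}+\epsilon}.
\]
\end{theorem}

\begin{rem}
The best saving that is valid for all cusp forms of degree $n\geq7$ therefore lies between $n/14$ and $(n+1)/4$. We do not determine it, and we do not prove the conjecture of Resnikoff and Salda\~na for any $F$.
\end{rem}

The exponent improves for matrices of bounded shape. We write $\min T$ for the minimum of $x^\top Tx$ over non-zero $x\in\Z^n$.

\begin{theorem}\label{th_shape}
Let $n\geq24$. For all $T$ with $\min T\gg(\det T)^{1/n}$, the bound \eqref{saving} holds with $\delta=7n/88$.
\end{theorem}

More than half of the saving comes from an estimate for Fourier--Jacobi coefficients. For $1\leq m<n$ write
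\[
F\begin{pmatrix}Z_1&z\\z^\top&\tau\end{pmatrix}=\sum_{S>0}\phi_S(\tau,z)e(\tr SZ_1),
\]
where $S$ has size $m$. With $v=\Im\tau$ and $y=\Im z$, the Petersson norm is given by
\[
\|\phi_S\|^2=\int|\phi_S(\tau,z)|^2(\det v)^k\exp\big(-4\pi\tr(Syv^{-1}y^\top)\big)\,d\mu(\tau,z),
\]
where $\mu$ is the invariant probability measure on the quotient by the Jacobi group of level $q$.

\begin{theorem}\label{th_fj}
If $m\leq n/2+1$, then
\[
\|\phi_S\|^2\ll_{F,\epsilon}(\det S)^{k-\frac{m-1}4+\epsilon}.
\]
\end{theorem}

The trivial exponent is $k$, and the exponent on average over $S$ is $k-(m+1)/2$, cf.\ \cite{Ya}. For large $m$ the theorem covers about half of the distance.

\subsection{The methods}
We follow Kohnen \cite{Ko1} and B\"ocherer--Kohnen \cite{BK} in viewing $a_F(T)$ as a Fourier coefficient of $\phi_S$, where $S$ is the upper left corner of $T$. They take $m=n-1$ and bound $\|\phi_S\|$ by means of a Dirichlet series. We take $m$ close to $9n/14$, and both halves of the argument have to change.

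The norm of $\phi_S$ is estimated in Section~\ref{sec_fj} by enlarging the index one column at a time. Prescribing a new column amounts to a projection in a representation of a finite Heisenberg group. After unfolding, we obtain an average of such projections over the short vectors of a symplectic lattice, and this average has small operator norm. The estimate deteriorates when the lattice is high in the cusp. We control this with a height function in the spirit of Eskin, Margulis and Mozes \cite{EMM}, for which we use an Eisenstein series near the boundary of its domain of convergence.

The remaining $n-m$ columns are prescribed all at once in Section~\ref{sec_geo}, using a Poincar\'e series on the Jacobi group. We use no cancellation between the double cosets. The saving comes from the decay of the matrix coefficients of the Weil representation, and the resulting weighted count is bounded by the constant term of a Siegel Eisenstein series. Decay of the Weil representation also underlies the bounds of Duke, Howe and Li \cite{DHL} for Hecke eigenvalues.

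\subsection{Sums of projections}\label{sec_proj}
The inequality behind the first half can be stated without automorphic forms. Let $A$ be a finite abelian group with a non-degenerate symmetric pairing $\langle\,,\rangle\colon A\times A\to\Q/\Z$. For an integer $c\geq0$, let $A[c]$ be the kernel of multiplication by $c$. Let $\omega$ be the standard symplectic form on $\cL=\Z^{2d}$.

A \emph{Heisenberg system} for $(A,\cL)$ is a Hilbert space with unitary operators $W(y)$, $y\in A\otimes\cL$, such that $W(y)W(y')$ is a scalar multiple of $W(y+y')$, and such that the commutator of $W(x\otimes v)$ and $W(x'\otimes v')$ is $e(\omega(v,v')\langle x,x'\rangle)$. For primitive $v\in\cL$, the operators $W(x\otimes v)$, $x\in A$, commute. The orthogonal projection onto one of their joint eigenspaces is called a \emph{$v$-projection}.

A \emph{Lagrangian} is a primitive isotropic sublattice $\Lambda\subseteq\cL$ of rank $d$. We define $c(v,\Lambda)\geq0$ by $\omega(v,\Lambda)=c(v,\Lambda)\Z$.

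\begin{theorem}\label{th_proj}
Let $v$ run over a finite set of primitive vectors. For each $v$ let $w_v\geq0$, and let $P_v$ be a $v$-projection. Then
\[
\Big\|\sum_vw_vP_v\Big\|\leq\sup_\Lambda\sum_vw_v\min\Big(1,\frac{|A[c(v,\Lambda)]|}{|A|^{1/2}}\Big),
\]
where $\Lambda$ runs over all Lagrangians.
\end{theorem}

Pairwise almost orthogonality would be too weak for us, because $P_v$ and $P_{v'}$ commute as soon as $\omega(v,v')=0$. Instead, we bound the spectral radius in an auxiliary norm of $\ell^1$-type. For qubits, the square of this norm is the stabilizer extent of Bravyi et al.\ \cite{BBCCGH}.

\subsection{Further remarks}
\begin{enumerate}
\item Holomorphy is used only in the translations \eqref{class1} and \eqref{class2}. The estimates themselves apply to every smooth function on $\Gamma\backslash\Sp_{2n}(\R)$ with rapidly decreasing derivatives. This includes vector-valued and non-holomorphic cusp forms.
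\item For $n=4,5,6$, Lemma~\ref{lm_opt} with $m=n-2$ gives the savings $3/16$, $3/10$ and $5/12$.
\item The exponents in Theorems~\ref{th_main} and~\ref{th_shape} differ because Lemma~\ref{lm_count} counts Lagrangians by covolume and ignores their shape. It would be interesting to remove this loss.
\end{enumerate}

\subsection{Notation}\label{sec_not}
Implied constants may depend on $n$, $q$ and $\epsilon$, and $\epsilon$ denotes an arbitrarily small positive number, not necessarily the same at each occurrence. We put $e(x)=e^{2\pi ix}$, $x_+=\max(x,0)$ and $T[U]=U^\top TU$.

Let $e_1,\ldots,e_n,f_1,\ldots,f_n$ be the standard basis of $\R^{2n}$, with $\omega(e_i,f_a)=\delta_{ia}$. The group $G=\Sp_{2n}(\R)$ acts on column vectors. For a subgroup $H$ we write $[H]=(H\cap\Gamma)\backslash H$, and Haar measures are normalized so that $[H]$ has volume one. Let
\[
N=\Big\{\begin{pmatrix}1&X\\0&1\end{pmatrix}:X\in\Sym_n(\R)\Big\},\qquad\psi_T\begin{pmatrix}1&X\\0&1\end{pmatrix}=e(\tr TX).
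\]
Throughout, $T$ is positive definite and $qT$ is half-integral, so that $\psi_T$ is trivial on $N\cap\Gamma$.

Replacing $T$ by $T[U]$ with $U\in\GL_n(\Z)$ replaces $F$ by one of finitely many cusp forms for $\Gamma$. We therefore always assume that $T$ is reduced. Thus $T=B^\top B$, where $B$ is upper triangular, $B_{ii}=t_i^{1/2}$, $|B_{ia}|\leq B_{ii}/2$ for $i<a$, and
\begin{equation}\label{reduced}
1\ll t_1\ll t_2\ll\cdots\ll t_n.
\end{equation}
We put $\Delta_l=t_1\cdots t_l$ and $g_T=\diag(B^{-1},B^\top)\in G$.

For $0\leq l\leq n$, let $U_l$ be the span of $e_1,\ldots,e_l$, and let $V_l$ be the span of the $e_i,f_i$ with $i>l$. The pointwise stabilizer of $U_l$ is the Jacobi group $J_l=H_l\rtimes G_l$, where $G_l=\Sp(V_l)$ and $H_l$ is the unipotent radical. The elements of $N$ for which $X$ is supported in the upper left $l\times l$ block form a central subgroup $Z_l$ of $J_l$. We put
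\[
\Gamma_l=J_l\cap\Gamma=(H_l\cap\Gamma)\rtimes(G_l\cap\Gamma),\qquad X_l=J_lg_T=g_TJ_l,
\]
and transport the Haar measure of $J_l$ to $X_l$ by $h\mapsto hg_T$. Note that
\[
G=X_0\supseteq X_1\supseteq\cdots\supseteq X_n=Ng_T.
\]
An element $g\in X_l$ acts on $U_l^\perp/U_l\cong V_l$ by an element $\bar g\in G_l$. The fibres of $g\mapsto\bar g$ are the cosets $H_lg$.

Let $\mathcal S$ be the space of smooth functions on $\Gamma\backslash G$ all of whose right derivatives decrease rapidly. For $\varphi\in\mathcal S$ we define the left $\Gamma_l$-invariant function
\[
\varphi_l(g)=\int_{[Z_l]}\varphi(zg)\overline{\psi_T(z)}\,dz,\qquad\text{and we set}\qquad\|\varphi_l\|^2=\int_{\Gamma_l\backslash X_l}|\varphi_l(g)|^2\,dg.
\]
The usual lift $\varphi$ of $F$ to $G$ lies in $\mathcal S$. Since $g_T\cdot i=iT^{-1}$, it satisfies
\begin{equation}\label{class1}
|\varphi_n(g_T)|=e^{-2\pi n}(\det T)^{-k/2}|a_F(T)|.
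\end{equation}
If $S$ is the upper left $m\times m$ block of $T$, then $X_m\cdot i$ consists of those $Z$ for which $(\Im Z)^{-1}$ has upper left block $S$. Hence
\begin{equation}\label{class2}
\|\varphi_m\|^2=e^{-4\pi m}(\det S)^{-k}\|\phi_S\|^2.
\end{equation}

\section{Properties of Heisenberg systems and symplectic lattices}

\subsection{Lagrangian states}
We use the notation of Section~\ref{sec_proj}. By the Stone--von Neumann theorem, every Heisenberg system is the tensor product of an irreducible system $\cH^0$ of dimension $|A|^d$ and a multiplicity space.

Let $\Lambda$ be a Lagrangian. The subgroup $A\otimes\Lambda$ is its own annihilator under the commutator pairing, and its joint eigenspaces in $\cH^0$ are lines. A unit vector in one of these lines is called a \emph{$\Lambda$-state}. Each $W(y)$ maps $\Lambda$-states to $\Lambda$-states. If $y\notin A\otimes\Lambda$, it changes the eigenvalues, so that
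\begin{equation}\label{orth}
(W(y)\sigma,\sigma)=0\qquad\text{for every $\Lambda$-state $\sigma$ and every }y\notin A\otimes\Lambda.
\end{equation}
For two Lagrangians we put
\[
\rho(\Lambda,\Lambda')=\Big(\frac{|(A\otimes\Lambda)\cap(A\otimes\Lambda')|}{|A|^d}\Big)^{1/2}.
\]

\begin{lemma}\label{lm_overlap}
If $\sigma$ is a $\Lambda$-state and $\sigma'$ is a $\Lambda'$-state, then $|(\sigma,\sigma')|$ is either $0$ or $\rho(\Lambda,\Lambda')$. In any Heisenberg system, joint eigenvectors $f$ of $A\otimes\Lambda$ and $f'$ of $A\otimes\Lambda'$ satisfy $|(f,f')|\leq\rho(\Lambda,\Lambda')\|f\|\|f'\|$.
\end{lemma}

\begin{proof}
Rescale the $W(y)$ with $y\in A\otimes\Lambda$ so that they fix $\sigma$. They then form a representation of $A\otimes\Lambda$, and their average is the projection onto $\C\sigma$. Thus
\[
|(\sigma,\sigma')|^2=|A|^{-d}\sum_{y\in A\otimes\Lambda}(W(y)\sigma',\sigma').
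\]
By \eqref{orth} only the $y\in(A\otimes\Lambda)\cap(A\otimes\Lambda')$ contribute, and on this group the summand is a character. This proves the first claim. The second follows, because a joint eigenvector is the tensor product of a state and a vector in the multiplicity space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_proj}]
We may work in $\cH^0$. Let $\|f\|_*$ be the infimum of $\sum|a_i|$ over all finite expansions $f=\sum a_i\sigma_i$, where each $\sigma_i$ is a state for some Lagrangian. This is a norm, and $\|f\|_*\geq\|f\|$. The operator $\sum w_vP_v$ is positive semidefinite, so its norm is an eigenvalue and is at most its operator norm with respect to $\|\cdot\|_*$. It therefore suffices to show that
\begin{equation}\label{atom}
\|P_v\sigma\|_*\leq\min\big(1,|A[c]|\,|A|^{-1/2}\big),\qquad c=c(v,\Lambda),
\end{equation}
for every $\Lambda$-state $\sigma$.

We have $P_v=|A|^{-1}\sum_{x\in A}\chi(x)W(x\otimes v)$ with $|\chi(x)|=1$. Hence $P_v\sigma$ is an average of states, and $\|P_v\sigma\|_*\leq1$. This settles the case $c=0$. Moreover, $x\otimes v\in A\otimes\Lambda$ holds exactly when $cx=0$, so that \eqref{orth} gives
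\[
\|P_v\sigma\|^2=(P_v\sigma,\sigma)\leq|A[c]|/|A|.
\]

Suppose that $c\neq0$, and let $\Lambda'$ be the Lagrangian containing $v$ and $\Lambda\cap v^\perp$. The latter is a primitive sublattice of rank $d-1$, so $\rho(\Lambda,\Lambda')\geq|A|^{-1/2}$. In an orthonormal basis of $\Lambda'$-states, $P_v$ is diagonal with entries $0$ and $1$. By Lemma~\ref{lm_overlap}, every non-zero coordinate of $P_v\sigma$ in this basis has absolute value at least $|A|^{-1/2}$. Consequently $\|P_v\sigma\|_*\leq|A|^{1/2}\|P_v\sigma\|^2$, and \eqref{atom} follows.
\end{proof}

\subsection{A height function}
A \emph{symplectic lattice} is the module $\cL=\Z^{2d}$ with the form $\omega$ and a norm $|v|=\|g^{-1}v\|$, where $g\in\Sp_{2d}(\R)$ and $\|\cdot\|$ is the Euclidean norm. For primitive $v$, the quotient $\cL_v=(\cL\cap v^\perp)/\Z v$ with the quotient norm is a symplectic lattice of rank $2d-2$.

A \emph{flag} is a chain $0=\Lambda_0\subset\cdots\subset\Lambda_d$ of primitive isotropic sublattices with $\Lambda_i$ of rank $i$. Its \emph{lengths} are the numbers $y_i=\operatorname{covol}(\Lambda_i)/\operatorname{covol}(\Lambda_{i-1})$. Let $\lambda_1\leq\cdots\leq\lambda_{2d}$ be the successive minima of $\cL$. Moving $g$ into a Siegel set shows that
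\begin{equation}\label{minima}
\lambda_i\lambda_{2d+1-i}\asymp1,
\end{equation}
and that some flag has lengths $y_i\asymp\lambda_i$. In particular $\lambda_d\ll1$. We define
\[
\alpha(\cL)=\frac1{\lambda_1\cdots\lambda_d}\gg1,\qquad\beta(\cL)=\sum_{\text{flags}}\ \prod_{i=1}^dy_i^{-2(d-i+1)(1+\epsilon_0)},
\]
where $\epsilon_0>0$ is fixed and small in terms of $\epsilon$. For $d=0$ we put $\beta=1$.

As a function of $g$, the sum $\beta$ is the spherical Borel Eisenstein series attached to the $(1+\epsilon_0)$-th power of the modulus character. It converges and has moderate growth by \cite[II.1.5]{MW}. If $g$ is multiplied on the right by an element of a fixed compact set, then all lengths change by bounded factors, and so do $\beta(\cL)$ and $\beta(\cL_v)$.

\begin{lemma}\label{lm_lattice}
Let $R\geq1$.
\begin{enumerate}
\item We have $\alpha(\cL)^{d+1}\ll\beta(\cL)$.
\item The sum of $\beta(\cL_v)$ over the primitive $v$ with $|v|\leq R$ is $\ll R^{2d+\epsilon}\beta(\cL)$.
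\item For every Lagrangian $\Lambda$ and every $b\in\mathbb N$ we have
\[
\#\{v\in\cL:|v|\leq R,\ b\mid c(v,\Lambda)\}\ll\alpha(\cL)R^{2d}\min(b,R)^{-d}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we keep only one flag with $y_i\asymp\lambda_i$. The sequences $2(d-i+1)$ and $\log\lambda_i^{-1}$ are both decreasing, and the first has mean $d+1$. The claim follows from Chebyshev's sum inequality.

Sorting the flags by $\Lambda_1=\Z v$ gives
\[
\beta(\cL)=\frac12\sum_{v\text{ primitive}}|v|^{-2d(1+\epsilon_0)}\beta(\cL_v),
\]
which implies (2).

The vectors in (3) lie in $\Lambda+b\cL$. Let $\lambda_i'\geq\lambda_i$ be the successive minima of this lattice. After scaling by $b^{-1/2}$ it is a symplectic lattice, so \eqref{minima} gives $\lambda_i'\lambda'_{2d+1-i}\asymp b$. The number of its points of norm at most $R$ is therefore
\[
\ll\prod_{i=1}^{2d}\Big(1+\frac R{\lambda_i'}\Big)\ll\prod_{i=1}^d\Big(1+\frac R{\lambda_i}+\frac{R^2}b\Big)\ll\alpha(\cL)\Big(R+\frac{R^2}b\Big)^d.\qedhere
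\]
\end{proof}

We combine this with Theorem~\ref{th_proj}.

\begin{lemma}\label{lm_operator}
Let $0\leq j<d$ and $l\geq0$ be integers, and put
\[
\theta=1-\frac{j+1}d,\qquad\theta'=1-\frac{j+1}{d+1},\qquad\eta=\min\Big(1,\frac{j+1}l\Big),
\]
with $\eta=1$ if $l=0$. Let $R\geq1$. Suppose that $A$ is generated by $l$ elements and that $|A|\ll R^{2l}$. If $v$ runs over a set of primitive vectors with $|v|\leq R$, and $P_v$ is a $v$-projection, then
\[
\Big\|\sum_v\beta(\cL_v)^\theta P_v\Big\|\ll R^{2d+\epsilon}|A|^{-\eta/2}\beta(\cL)^{\theta'}.
\]
\end{lemma}

\begin{proof}
Fix a Lagrangian $\Lambda$, and let $\kappa_v$ denote the minimum in Theorem~\ref{th_proj}. With $b=\gcd(c(v,\Lambda),|A|)$ we have $\kappa_v\leq\min(1,b^l|A|^{-1/2})$. Since $l\eta\leq j+1$, this gives
\[
\kappa_v\ll\min(b,R)^{j+1}|A|^{-\eta/2}.
\]
Indeed, for $b\leq R$ we use $\min(1,x)\leq x^\eta$, and for $b>R$ we use $|A|^{\eta/2}\ll R^{j+1}$.

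Note that $(j+1)/(1-\theta)=d$. Applying Lemma~\ref{lm_lattice}(3) to each divisor $b$ of $|A|$, we obtain
\[
\Big(\sum_v\kappa_v^{1/(1-\theta)}\Big)^{1-\theta}\ll\big(\alpha(\cL)R^{2d+\epsilon}\big)^{1-\theta}|A|^{-\eta/2}.
\]
By H\"older's inequality and Lemma~\ref{lm_lattice}(2),
\[
\sum_v\beta(\cL_v)^\theta\kappa_v\ll R^{2d+\epsilon}|A|^{-\eta/2}\beta(\cL)^\theta\alpha(\cL)^{1-\theta}.
\]
We conclude with Lemma~\ref{lm_lattice}(1), since $\theta+(1-\theta)/(d+1)=\theta'$.
\end{proof}

\section{The Fourier--Jacobi estimate}\label{sec_fj}

In this section and the next we fix $1\leq m<n$ and put
\[
j=n-m,\qquad\eta_0=1,\qquad\eta_l=\min\Big(1,\frac{j+1}l\Big)\quad(l\geq1).
\]
Our aim here is the following bound.

\begin{prop}\label{pro_fj}
For $\varphi\in\mathcal S$ we have
\[
\|\varphi_m\|^2\ll_\varphi\Delta_m^\epsilon\prod_{i<a\leq m}\Big(\frac{t_i}{t_a}\Big)^{1/2}\prod_{l=1}^{m-1}\Delta_l^{-\eta_l/2}.
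\]
\end{prop}

\subsection{Thickening}
Fix a compact neighbourhood $\Omega_l$ of the identity in $J_l$. Sums over $\fD$ will run over a fixed finite set of left-invariant differential operators on $G$.

\begin{lemma}\label{lm_thick}
Let $l<l'$. Let $w\geq0$ be a continuous left $\Gamma_{l'}$-invariant function on $X_l$ such that $w(gh)\asymp w(g)$ for $h\in\Omega_l$. Then
\[
\int_{\Gamma_{l'}\backslash X_{l'}}w|\varphi_{l'}|^2\ll\frac{\Delta_l^{(2n-l+1)/2}}{\Delta_{l'}^{(2n-l'+1)/2}}\sum_\fD\int_{\Gamma_{l'}\backslash X_{l'}\Omega_l}w|(\fD\varphi)_{l'}|^2,
\]
where the integral on the right is taken with respect to the measure of $X_l$.
\end{lemma}

\begin{proof}
Sobolev's inequality on $J_l$ gives
\[
|\varphi_{l'}(g)|^2\ll\sum_\fD\int_{\Omega_l}|(\fD\varphi)_{l'}(gh)|^2\,dh.
\]
The image of the Haar measure of $J_{l'}\times\Omega_l$ under multiplication has bounded density with respect to the Haar measure of $J_l$.

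It remains to compare normalizations. In the coordinate $g=g_Th$, the measure of $X_l$ is Haar measure multiplied by the modulus of $\operatorname{Ad}(g_T)$ on $\operatorname{Lie}(J_l)=\Sym^2(U_l^\perp)$. The space $U_l^\perp$ has dimension $2n-l$, and $g_T$ acts on it with determinant $\Delta_l^{-1/2}$. So this modulus is $\Delta_l^{-(2n-l+1)/2}$. The same holds for $l'$.
\end{proof}

\subsection{The Heisenberg system of a Jacobi group}\label{sec_system}
For $a,b\in\R^{2n}$ we denote by $ab\in\operatorname{Lie}(G)$ the map $y\mapsto\omega(a,y)b+\omega(b,y)a$. The map $x\otimes v\mapsto\exp(xv)$ identifies $U_l\otimes V_l$ with $H_l/Z_l$. For $x,x'\in U_l$ and $v,v'\in V_l$ one computes
\begin{equation}\label{comm}
[xv,x'v']=\omega(v,v')\,xx',\qquad\psi_T(\exp(xx'))=e(\langle x,x'\rangle),
\end{equation}
where $\langle x,x'\rangle=2x^\top Tx'$.

Let $d=n-l$, and identify $V_l\cap\Z^{2n}$ with $\Z^{2d}$. The form $\langle\,,\rangle$ is integral on $L=U_l\cap q\Z^{2n}$. Let $L^*\subseteq U_l$ be the dual lattice and put
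\[
A_l=L^*/L.
\]
This group is generated by $l$ elements and has order $\asymp\Delta_l$. The group $H_l\cap\Gamma$ contains $\exp(xv)$ for $x\in L$ and $v\in\Z^{2d}$, and its image in $H_l/Z_l$ is $L\otimes\Z^{2d}$.

Let $\cH_l\subseteq L^2([H_l])$ be the subspace on which $Z_l$ acts by $\psi_T$. By \eqref{comm}, \emph{left} translation by any lift of an element of $L^*\otimes\Z^{2d}$ preserves $\cH_l$, and lifts of elements of $L\otimes\Z^{2d}$ act by scalars. Thus $\cH_l$ is a Heisenberg system for $(A_l,\Z^{2d})$, up to the sign of the pairing, which is immaterial. For every $g\in X_l$, the function $h\mapsto\varphi_l(hg)$ lies in $\cH_l$.

\subsection{Adding one column}
For $g\in X_l$, let $\cL(g)$ be the symplectic lattice $\Z^{2d}$ with the norm $|v|_g=\|\bar g^{-1}v\|$. For $0\leq l\leq m$ we put
\[
M_l(\varphi)=\int_{\Gamma_l\backslash X_l}\beta(\cL(g))^{\theta_l}|\varphi_l(g)|^2\,dg,\qquad\theta_l=1-\frac{j+1}{n-l+1}.
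\]

\begin{lemma}\label{lm_step}
For $0\leq l<m$ we have
\[
M_{l+1}(\varphi)\ll t_{l+1}^\epsilon\,\Delta_l^{-\eta_l/2}\prod_{i\leq l}\Big(\frac{t_i}{t_{l+1}}\Big)^{1/2}\sum_\fD M_l(\fD\varphi).
\]
\end{lemma}

\begin{proof}
Write $t=t_{l+1}$, $d=n-l$ and $v_0=e_{l+1}$. On $X_{l+1}$ we have $|v_0|_g=t^{1/2}$, and the lattice in the definition of $M_{l+1}$ is $\cL(g)_{v_0}$. Choose $R\asymp t^{1/2}$ with $R\geq1$ such that $|v_0|_g\leq R$ on $X_{l+1}\Omega_l$. For $g\in X_l$ put
\[
w(g)=\beta(\cL(g)_{v_0})^{\theta_{l+1}}\mathbf 1_{|v_0|_g\leq R}.
\]
This function is left invariant under $H_lJ_{l+1}$. Applying Lemma~\ref{lm_thick} to its first factor, we find that
\begin{equation}\label{step1}
M_{l+1}(\varphi)\ll\frac{\Delta_l^{1/2}}{t^{d+l/2}}\sum_\fD K(\fD\varphi),\qquad K(\varphi)=\int_{\Gamma_{l+1}\backslash X_l}w|\varphi_{l+1}|^2.
\end{equation}

For $\mu\in L^*$ we define, using the probability measure on $U_l/L$,
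\[
\varphi_{l,\mu}(g)=\int_{U_l/L}\varphi_l(\exp(xv_0)g)\,e(-\langle x,\mu\rangle)\,dx.
\]
Let $\mu_0\in L^*$ be given by $\psi_T(\exp(xv_0))=e(\langle x,\mu_0\rangle)$. The function $\varphi_{l+1}$ is a Fourier coefficient of $\varphi_{l,\mu_0}$ along the group $\exp(\R v_0v_0)$, which is central in $J_{l+1}$. By the Cauchy--Schwarz inequality, $K(\varphi)$ can only increase if we replace $\varphi_{l+1}$ by $\varphi_{l,\mu_0}$.

Let $\Gamma'=(H_l\cap\Gamma)\Gamma_{l+1}$ be the stabilizer in $\Gamma_l$ of $v_0$ modulo $U_l$. The elements $\exp(xf_{l+1})$ with $x\in L$ represent $\Gamma_{l+1}\backslash\Gamma'$. By \eqref{comm} we have
\[
|\varphi_{l,\mu_0}(\exp(xf_{l+1})g)|=|\varphi_{l,\mu_0-x}(g)|.
\]
The operator $P\colon\varphi_l\mapsto\sum_{\mu\in\mu_0+L}\varphi_{l,\mu}$ acts on $\cH_l$ as the projection onto a joint eigenspace of the left translations by $\exp(xv_0)$, $x\in L^*$. So it is a $v_0$-projection. Parseval's identity on $[H_l]$ now gives
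\[
K(\varphi)\leq\int_{\Gamma'\backslash X_l}w\sum_{\mu\in\mu_0+L}|\varphi_{l,\mu}|^2=\int_{\Gamma'\backslash X_l}w|P\varphi_l|^2.
\]

The cosets $\Gamma'\backslash\Gamma_l$ have representatives $\gamma\in G_l\cap\Gamma$, and they correspond injectively to the primitive vectors $v=\gamma^{-1}v_0$. We have $(P\varphi_l)(\gamma g)=(P_v\varphi_l)(g)$ for a $v$-projection $P_v$, because $\exp(xv_0)\gamma=\gamma\exp(xv)$. Hence
\[
K(\varphi)\leq\int_{[G_l]}\ \sum_{|v|_g\leq R}\beta(\cL(g)_v)^{\theta_{l+1}}\int_{[H_l]}|(P_v\varphi_l)(hg)|^2\,dh\,d\bar g.
\]
By \eqref{reduced} we have $|A_l|\ll R^{2l}$. For each $\bar g$ we may therefore apply Lemma~\ref{lm_operator}, in which $\theta=\theta_{l+1}$ and $\theta'=\theta_l$. This yields
\[
K(\varphi)\ll t^{d+\epsilon}\Delta_l^{-\eta_l/2}M_l(\varphi),
\]
and the lemma follows from \eqref{step1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro_fj}]
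Since $\theta_m=0$, we have $M_m(\varphi)=\|\varphi_m\|^2$. The integral $M_0(\varphi)$ does not depend on $T$. It is finite for every $\varphi\in\mathcal S$, because $\beta$ has moderate growth. It remains to apply Lemma~\ref{lm_step} for $l=m-1,\ldots,0$.
\end{proof}

\section{The geometric estimate}\label{sec_geo}

We now assume that $2\leq m<n$ and put
\[
E=\sum_{i=1}^j\min\Big(i,\frac m2\Big)-1,\qquad\Pi=\prod_{m<i<a\leq n}\Big(\frac{t_a}{t_i}\Big)^{1/2}.
\]

\begin{prop}\label{pro_geo}
For $\varphi\in\mathcal S$ we have
\[
|\varphi_n(g_T)|^2\ll\Delta_n^\epsilon\,\Pi\,\Delta_m^{-E/m}\prod_{i\leq m<a}\Big(\frac{t_i}{t_a}\Big)^{1/2}\sum_\fD\|(\fD\varphi)_m\|^2.
\]
\end{prop}

We abbreviate $H=H_m$, $A=A_m$, $N_H=N\cap H$ and $N'=N\cap G_m$. Let $\mathcal B\subseteq G_m=\Sp_{2j}(\R)$ be the image of $X_n\Omega_m$ under $g\mapsto\bar g$. Let $\Lambda\subseteq\Z^{2j}$ be the Lagrangian spanned by $e_{m+1},\ldots,e_n$. For $\gamma\in\Sp_{2j}(\Z)$ we put $\rho(\gamma)=\rho(\Lambda,\gamma^{-1}\Lambda)$, and we define
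\[
\Sigma=\sup_{g\in\mathcal B}\int_{[N']}\ \sum_{\gamma\in(N'\cap\Gamma)\backslash(G_m\cap\Gamma)}\rho(\gamma)\mathbf 1_{\mathcal B}(\gamma ug)\,du.
\]
The proposition is a consequence of the following two lemmas, in which $\Delta'=t_{m+1}\cdots t_n$.

\begin{lemma}\label{lm_poinc}
We have $\int_{\Gamma_n\backslash X_n\Omega_m}|\varphi_n|^2\leq\Sigma\,\|\varphi_m\|^2$.
\end{lemma}

\begin{lemma}\label{lm_count}
We have $\Sigma\ll\Pi\,(\Delta')^{(j+1)/2+\epsilon}\Delta_m^{-E/m}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pro_geo}, assuming the lemmas]
We apply Lemma~\ref{lm_thick} with $l=m$, $l'=n$ and $w=1$. The factor in front of the sum is $\Delta_m^{j/2}(\Delta')^{-(n+1)/2}$. Multiplying it by $(\Delta')^{(j+1)/2}$ gives $\Delta_m^{j/2}(\Delta')^{-m/2}$, which is the product in the proposition.
\end{proof}

\subsection{A Poincar\'e series}
\begin{proof}[Proof of Lemma~\ref{lm_poinc}]
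Let $I$ denote the integral in question. Let $\Psi$ be the function on $X_m$ that equals $\varphi_n$ on $X_n\Omega_m$ and vanishes elsewhere. It transforms by $\psi_T$ under $N$ and has compact support modulo $\Gamma_n=N\cap\Gamma$. Put
\[
\Theta(g)=\sum_{\gamma\in(N_H\cap\Gamma)\backslash(H\cap\Gamma)}\Psi(\gamma g),\qquad\mathcal P(g)=\sum_{\gamma\in(N'\cap\Gamma)\backslash(G_m\cap\Gamma)}\Theta(\gamma g).
\]
Then $\mathcal P$ is the sum of the translates of $\Psi$ over $\Gamma_n\backslash\Gamma_m$. Unfolding gives $\int_{\Gamma_m\backslash X_m}\varphi_m\overline{\mathcal P}=I$. By the Cauchy--Schwarz inequality it suffices to show that $\|\mathcal P\|^2\leq\Sigma I$.

By \eqref{comm}, the summands of $\Theta$ transform under $N_H$ by distinct characters. Hence
\[
\xi(\bar g)^2:=\int_{[H]}|\Theta(hg)|^2\,dh=\int_{(N_H\cap\Gamma)\backslash H}|\Psi(hg)|^2\,dh.
\]
The second expression shows that $\xi$ is left $N'$-invariant and supported in $\mathcal B$, and that $\int_{(N'\cap\Gamma)\backslash G_m}\xi^2=I$.

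All these characters agree on the elements $\exp(xv)$ with $x\in L^*$ and $v\in\Lambda$. So $h\mapsto\Theta(hg)$ is a joint eigenvector of $A\otimes\Lambda$ in $\cH_m$. For $\gamma\in G_m\cap\Gamma$ it follows that $h\mapsto\Theta(\gamma hg)$ is a joint eigenvector of $A\otimes\gamma^{-1}\Lambda$ of norm $\xi(\gamma\bar g)$. Lemma~\ref{lm_overlap} gives
\[
\|\mathcal P\|^2\leq\int_{[G_m]}\sum_{\gamma,\gamma'}\rho(\gamma^{-1}\Lambda,\gamma'^{-1}\Lambda)\,\xi(\gamma g)\xi(\gamma'g)\,dg.
\]
By symmetry and the inequality $2xy\leq x^2+y^2$, we may replace $\xi(\gamma g)\xi(\gamma'g)$ by $\xi(\gamma g)^2\mathbf 1_{\mathcal B}(\gamma'g)$. Unfolding the sum over $\gamma$, we obtain
\[
\|\mathcal P\|^2\leq\int_{(N'\cap\Gamma)\backslash G_m}\xi(g)^2\sum_{\gamma'}\rho(\gamma')\mathbf 1_{\mathcal B}(\gamma'g)\,dg.
\]
Since $\xi$ is $N'$-invariant, we can integrate over $[N']$ first, and the right hand side is at most $\Sigma I$.
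\end{proof}

\subsection{The weighted count}
We recall some classical facts from the theory of Siegel Eisenstein series, see \cite{Ma}. The lower halves $(C,D)$ of matrices in $\Sp_{2j}(\Z)$ are considered up to left multiplication by $\GL_j(\Z)$.

The classes with $\operatorname{rank}C=r\geq1$ correspond bijectively to pairs $(Q,R)$, where $Q\in\Z^{j\times r}$ runs over representatives of the primitive matrices modulo $\GL_r(\Z)$, and $R\in\Sym_r(\Q)$. The non-zero elementary divisors $c_1\mid\cdots\mid c_r$ of $C$ are the invariants of the finite group $\Z^r/\{x\in\Z^r:Rx\in\Z^r\}$, and
\begin{equation}\label{maass}
|\det(CZ+D)|=c_1\cdots c_r\,|\det(Z[Q]+R)|.
\end{equation}
For $s>r$ and positive definite $Y_1$ we have
\begin{equation}\label{arch}
\int_{\Sym_r(\R)}|\det(X+iY_1)|^{-s}\,dX\ll_s(\det Y_1)^{(r+1)/2-s}.
\end{equation}
Finally, Koecher's series $\sum_Q\det(Q^\top Q)^{-s}$ converges for $s>j/2$.

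\begin{proof}[Proof of Lemma~\ref{lm_count}]
We extend the sum in $\Sigma$ to the full modular group. Let $B'$ be the lower right $j\times j$ block of $B$, and put $T'=B'^\top B'$. For $g\in\mathcal B$ we have $\Im(g\cdot i)\asymp T'^{-1}$ as quadratic forms. Write $ug\cdot i=Z=X+iY$, so that $Y\asymp T'^{-1}$. If $\gamma ug\in\mathcal B$, then also $\Im\gamma Z\asymp T'^{-1}$, and therefore $|\det(CZ+D)|\asymp1$.

If two such $\gamma$ belong to the same class $(C,D)$, they differ by a matrix $U\in\GL_j(\Z)$ with $T'[U]\asymp T'$. Since $T'$ is reduced, the entries of such a matrix satisfy $U_{ia}\ll(t_a/t_i)^{1/2}$, where we use the indices $m<i,a\leq n$. So there are $O(\Pi)$ of them.

For the classes of rank $r$ we put
\[
s_r=\frac{j+r}2+1,\qquad s=s_r+\epsilon.
\]
Then $\Sigma\ll\Pi\sup_Y\sum_{r=0}^j\Sigma_r$, where $\Sigma_0=1$ and
\[
\Sigma_r=\int_{\Sym_j(\R)/\Sym_j(\Z)}\ \sum_{\substack{(C,D)\\\operatorname{rank}C=r}}\rho(\gamma)|\det(CZ+D)|^{-s}\,dX.
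\]

The group $(A\otimes\Lambda)\cap(A\otimes\gamma^{-1}\Lambda)$ is the kernel of $C$ on $A^j$. Hence
\[
\rho(\gamma)=\prod_{i=1}^r\Big(\frac{|A[c_i]|}{|A|}\Big)^{1/2}.
\]
The map $X\mapsto X[Q]$ is a surjective homomorphism of tori. By \eqref{maass} and \eqref{arch} we obtain
\begin{equation}\label{factor}
\Sigma_r\ll\sum_Q(\det Y[Q])^{-\frac{j+1}2-\epsilon}\sum_{R\in\Sym_r(\Q)/\Sym_r(\Z)}\ \prod_{i=1}^rc_i^{-s}\Big(\frac{|A[c_i]|}{|A|}\Big)^{1/2}.
\end{equation}

Put $\tau=\Delta_m^{1/m}$, so that $1\ll\tau\ll t_{m+1}$ and $|A|\asymp\tau^m$. The eigenvalues of $Y$ are comparable to the numbers $1/t_a$ with $a>m$. Thus
\[
\det Y[Q]\gg\frac{\det(Q^\top Q)}{t_nt_{n-1}\cdots t_{n-r+1}}\gg\frac{\tau^{j-r}}{\Delta'}\det(Q^\top Q),
\]
and the sum over $Q$ in \eqref{factor} is
\begin{equation}\label{Qsum}
\ll(\Delta')^{(j+1)/2+\epsilon}\,\tau^{-(j-r)(j+1)/2}.
\end{equation}

We turn to the sum over $R$. A class $R$ is determined by the sublattice $\{x\in\Z^r:Rx\in\Z^r\}$ and a symmetric $\Q/\Z$-valued form on the quotient. Given $c_1\mid\cdots\mid c_r$, the formula for the degree of a Hecke operator on $\GL_r$ shows that there are $\ll c_r^{\epsilon/2}\prod_ic_i^{2i-r-1}$ sublattices. The number of forms is at most $\prod_ic_i^{r-i+1}$. So the number of classes $R$ with these invariants is $\ll c_r^{\epsilon/2}\prod_ic_i^i$.

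Put
\[
\nu_i=\min\Big(\frac m2,s_r-i\Big)\quad(i<r),\qquad\nu_r=\min\Big(\frac m2,s_r-r\Big)-1.
\]
Then $0\leq\nu_i\leq m/2$. Since $|A[c]|\leq\min(|A|,c^m)$, we have
\[
\Big(\frac{|A[c_i]|}{|A|}\Big)^{1/2}\leq\Big(\frac{|A[c_i]|}{|A|}\Big)^{\nu_i/m}\ll\Big(\frac{c_i}\tau\Big)^{\nu_i}.
\]
The exponent $i-s+\nu_i$ is negative for $i<r$, and it is at most $-1-\epsilon$ for $i=r$. Consequently the sum over $R$ is
\begin{equation}\label{Rsum}
\ll\tau^{-\sum\nu_i}\sum_{c_1\mid\cdots\mid c_r}c_r^{-1-\epsilon/2}\ll\tau^{-\sum\nu_i}.
\end{equation}

Finally, $\sum_{i\leq r}(s_r-i)=r(j+1)/2$ and $s_r\leq j+1$. The total exponent of $\tau^{-1}$ in \eqref{Qsum} and \eqref{Rsum} is therefore
\[
\frac{j(j+1)}2-1-\sum_{i=1}^r\Big(s_r-i-\frac m2\Big)_+\geq\frac{j(j+1)}2-1-\sum_{i=1}^j\Big(i-\frac m2\Big)_+=E.
\]
This gives $\Sigma_r\ll(\Delta')^{(j+1)/2+\epsilon}\tau^{-E}$ for $r\geq1$. The same bound holds for $r=0$, because $\Delta'\gg\tau^j$.
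\end{proof}

\section{The endgame}

We begin with Theorem~\ref{th_fj}. We may assume that $S$ is reduced, and we extend it to a reduced matrix $T=\diag(S,t,\ldots,t)$ with a large integer $t$. For $m\leq n/2+1$ we have $\eta_l=1$ for all $l<m$. Proposition~\ref{pro_fj} and \eqref{reduced} then give
\[
\|\varphi_m\|^2\ll_\varphi\Delta_m^\epsilon\prod_{i=1}^mt_i^{-(i-1)/2}\ll\Delta_m^{-(m-1)/4+\epsilon}.
\]
In view of \eqref{class2}, this is the assertion.

For the other two theorems we combine Propositions~\ref{pro_fj} and~\ref{pro_geo}. Put $u_0=t_1$ and $u_z=t_{z+1}/t_z$ for $1\leq z<n$. Then $u_z\gg1$ and $\Delta_l=\prod_{z<l}u_z^{l-z}$. For every $2\leq m<n$ we obtain
\begin{equation}\label{master}
|\varphi_n(g_T)|^2\ll_\varphi(\det T)^\epsilon\prod_{z=0}^{n-1}u_z^{-h(z)},
\end{equation}
where
\[
h(z)=\begin{cases}\displaystyle\frac{z(n-z)}2+\frac12\sum_{l=1}^{m-1}\eta_l(l-z)_++\frac{(m-z)E}m,&z\leq m,\\[3mm]\displaystyle\frac{(2m-z)(n-z)}2,&z>m.\end{cases}
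\]

\begin{lemma}\label{lm_opt}
Let $c>0$. If $h(0)\geq cn$ and $2m-n+1\geq2c$, then $\delta=c/2$ is a saving.
\end{lemma}

\begin{proof}
By \eqref{class1} and \eqref{master}, it suffices to show that $h(z)\geq c(n-z)$ for $0\leq z<n$. This is immediate for $z>m$ and for $2c\leq z\leq m$. In the remaining range we use $\eta_l\leq1$ and $E\leq jm/2$ to get
\[
h(z)-h(0)\geq\frac{z(n-z)}2-\frac12\sum_{l=1}^{m-1}\min(l,z)-\frac{jz}2=-\frac{z(z-1)}4\geq-cz.\qedhere
\]
\end{proof}

It remains to choose $m$. We have
\[
h(0)=\frac12\sum_{l=1}^{m-1}\min(l,j+1)+\sum_{i=1}^j\min\Big(i,\frac m2\Big)-1.
\]
The first sum is at least $(j+1)(m-1)-j(j+1)/2$, and the second is at least $jm/2-(m-1)^2/8$. With $j=n-m$ this gives
\begin{equation}\label{hzero}
h(0)\geq-\frac{11}8m^2+\frac32mn-\frac{n^2}4+\frac{3(2m-n)}4-\frac{13}8.
\end{equation}

To prove Theorem~\ref{th_main}, we take $m=\lceil9n/14-1/2\rceil$ and write $m=9n/14+x$ with $|x|\leq1/2$. Then $2m-n+1\geq2n/7$, and \eqref{hzero} becomes
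\[
h(0)-\frac{n^2}7\geq\frac{5n^2}{1568}+\frac{(12-15x)n}{56}+\frac{3x}2-\frac{11x^2}8-\frac{13}8.
\]
The right hand side is concave in $x$. Its values at $x=1/2$ and $x=-1/2$ are
\[
\frac{5n^2}{1568}+\frac{9n}{112}-\frac{39}{32}\qquad\text{and}\qquad\frac{5n^2}{1568}+\frac{39n}{112}-\frac{87}{32},
\]
and both are positive for $n\geq11$. For $n=7,8,9,10$ we have $m=4,5,6,6$ and $h(0)=7,\frac{19}2,12,\frac{31}2$, respectively. Thus $h(0)\geq n^2/7$ for all $n\geq7$, and Lemma~\ref{lm_opt} with $c=n/7$ gives Theorem~\ref{th_main}.

In the situation of Theorem~\ref{th_shape} we have $u_0\asymp(\det T)^{1/n}$ and $u_z\asymp1$ for $z\geq1$. By \eqref{master}, the bound \eqref{saving} then holds with $\delta=h(0)/(2n)$. We take $m=\lceil6n/11\rceil=6n/11+x$ with $0\leq x<1$. Now \eqref{hzero} gives
\[
h(0)\geq\frac{7n^2}{44}+\frac{3n}{44}+\frac{3x}2-\frac{11x^2}8-\frac{13}8\geq\frac{7n^2}{44}
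\]
for $n\geq24$. This proves Theorem~\ref{th_shape}.

\end{document}
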